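\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand\R{\mathbb{R}}
\newcommand\p{\partial}
\newcommand\e{\varepsilon}
\newcommand\Ac{\mathscr{A}}
\newcommand\Bc{\mathscr{B}}
\newcommand\Rc{\mathscr{R}}
\newcommand\Tc{\mathscr{T}}
\newcommand\F{\mathcal{F}}
\newcommand\one{\mathbf{1}}

\begin{document}

\title{Non-uniqueness and uniqueness for degenerate diffusions\\ with measurable coefficients}
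\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a degenerate Kolmogorov operator with measurable, uniformly elliptic diffusion coefficients need not determine a diffusion, however low the dimension. The first main result is a time-independent function $a$, bounded above and away from zero and smooth outside a Cantor set of arbitrarily small dimension, for which the planar system $dX=V\,dt$, $dV=\sqrt{a(X,V)}\,dW$ has two strong Feller solutions whose transition densities, from the origin at time one, are almost mutually singular. It follows that uniqueness in law fails for every degenerate Kolmogorov structure, and for Asian option models with local volatility. The second main result is a converse: the planar system is well posed for every measurable $a$, bounded above and away from zero, whose discontinuities at zero velocity form a set of Hausdorff dimension zero.
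\end{abstract}

\section{Introduction}\label{sec:intro}

We ask whether an $\R^d$-valued diffusion is determined by its generator when the latter is a Kolmogorov operator
\begin{equation}\label{eq:A}
 \Ac=\frac12\sum_{i,j=1}^{p_0}a_{ij}(z)\p_{z_iz_j}+\langle Bz,\nabla_z\rangle,\qquad z\in\R^d,
\end{equation}
with merely measurable coefficients. Here $1\le p_0\le d$ and $B$ is a constant matrix. The case of interest is the degenerate one, $p_0<d$. Two hypotheses are in force, the first of which is the parabolic H\"ormander condition for \eqref{eq:A}.

\begin{assumption}\label{ass:B}
The only $B$-invariant subspace that contains the first $p_0$ coordinate vectors is $\R^d$.
\end{assumption}

\begin{assumption}\label{ass:a}
The matrix $(a_{ij})$ is symmetric and Borel measurable, with eigenvalues in $[M^{-1},M]$ for some $M\ge1$.
\end{assumption}

The prototype, with $d=2$ and $p_0=1$, is the Langevin system
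\begin{equation}\label{eq:L}
\begin{cases}
 dX_t=V_t\,dt,\\
 dV_t=\sqrt{a(X_t,V_t)}\,dW_t,
\end{cases}
\end{equation}
whose generator is $\frac12a\,\p_{vv}+v\,\p_x$. We write $z=(x,v)$, call the line $\{v=0\}$ the \emph{axis}, and denote by $\Bc_M$ the set of Borel functions from $\R^2$ to $[M^{-1},M]$. Solutions are weak solutions, and \emph{uniqueness} means uniqueness in law, that is, uniqueness for the martingale problem.

With regular coefficients the picture is clear. Lanconelli, Pagliarani and Pascucci \cite{LPP} proved that a strong Markov process generated by such an operator on a domain $D$, with intrinsically H\"older coefficients, has a continuous transition density on $D$, whatever it does outside $D$. Menozzi \cite{Men} and Priola \cite{Pri} proved uniqueness for continuous coefficients. The measurable case became accessible only this year, with the solution of the kinetic Krylov--Safonov problem posed in \cite{Sil}. Special cases are treated in \cite{Zhu,LMM}; the general estimates are in Hao and Zhang \cite{HZ}, and in the exposition \cite{LMMNSZ} of a proof that its authors credit to an AI system. In particular, by \cite{HZ}, system \eqref{eq:L} has a solution for every $a\in\Bc_M$, each solution has a density at almost every time, and the Kolmogorov equation satisfies Harnack and H\"older estimates.

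These results leave uniqueness open. For non-degenerate equations with measurable coefficients it holds in the plane (Krylov \cite{Kry69}), and it holds on the line even when the coefficients depend on time \cite[Exercise 7.3.3]{SV}. Nadirashvili \cite{Nad} showed that it fails in dimension three and higher; see also \cite{Saf99}. His example settles the case $p_0\ge3$. System \eqref{eq:L}, on the other hand, is planar, time-homogeneous and driven by a single Brownian motion, so each of these analogies suggests that it is well posed.

\subsection{Main results and comparison with earlier work}

Our first main result says that it is not.

\begin{theorem}[\bf Non-uniqueness]\label{th:non}
For every $\e\in\,]0,1[$ there are $M\ge1$, a Cantor set $K\subset\R$ of Hausdorff dimension less than $\e$, and $a\in\Bc_M$, of class $C^\infty$ on $D:=\R^2\setminus(K\times\{0\})$ and with $a(-z)=a(z)$, such that \eqref{eq:L} has two solutions from each starting point $z$. Their laws $P_z^+$ and $P_z^-$ have the following properties:
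\begin{enumerate}
\item[a)] $P^+_z\ne P^-_z$ for every $z\in\R^2$, and
\begin{equation}\label{eq:split}
 P^+_0(X_1>0)>1-\e,\qquad P^-_0(X_1<0)>1-\e;
\end{equation}
\item[b)] there are smooth $a_k^\pm\in\Bc_M$, equal to $a$ outside strips that shrink to the axis, such that the law of the solution with coefficient $a_k^\pm$ converges weakly to $P_z^\pm$ for every $z$;
\item[c)] both families are strong Markov and strong Feller. They have transition densities $\Gamma^\pm(t,z;\cdot)$ for all $t>0$ and $z\in\R^2$, and $\Gamma^\pm(\cdot,z;\cdot)$ are smooth solutions of the forward Kolmogorov equation on $]0,\infty[\,\times D$.
\end{enumerate}
\end{theorem}

Thus the local densities studied in \cite{LPP} need not be determined by the local generator, even when the process is strong Feller and spends no time outside $D$. Smoothing the coefficient does not select one solution either. The equation is symmetric under $z\mapsto-z$, and each of $P_0^\pm$ breaks this symmetry.

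The proof starts from a time change, which turns \eqref{eq:L} into an ordinary differential equation driven by a Brownian motion $\beta$:
\begin{equation}\label{eq:O}
 \xi_s=x+\int_0^s\beta_u\,b(\xi_u,\beta_u)\,du,\qquad \beta_0=v,\qquad b=1/a.
\end{equation}
Suppose that $b$ contains a ``cell'' which sends the particle to the right, except with a small probability $\delta$. We place five small copies of the cell in a row and connect them by a \emph{symmetric} field, which moves the particle to a neighbouring copy according to the outcome of each visit. A single wrong outcome is then corrected, and the whole arrangement is again a cell with error at most $\delta$. Iterating, the asymmetric part of the coefficient retreats to arbitrarily small scales while its effect persists. This is error correction in the manner of von Neumann \cite{vN} and Moore and Shannon \cite{MS}. The idea of hiding the difference between two approximations at infinitely small scales is that of \cite{Nad}. The mechanism here is different, and relies on the change of sign of the velocity. It also differs from the Peano-type examples of \cite{CdRM}, which need an irregular drift.

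The construction is local and carries over to many other equations.

\begin{theorem}\label{th:gen}
Let $\mu:\R^d\to\R^d$ and $\Sigma:\R^d\to\R^{d\times m}$ be smooth, with at most linear growth. Let $\ell,z_0\in\R^d$, set $\psi=\langle\ell,\mu\rangle$, and assume that
\begin{equation}\label{eq:turn}
 \Sigma^\top\ell=0\ \text{ near }z_0,\qquad \psi(z_0)=0,\qquad (\Sigma^\top\nabla\psi)(z_0)\neq0 .
\end{equation}
For every $\e\in\,]0,1[$ there are $T>0$ and a Borel function $\alpha$, bounded above and away from zero and smooth outside a compact set of Hausdorff dimension less than $d-2+\e$, such that
\begin{equation}\label{eq:G}
 dZ_t=\mu(Z_t)\,dt+\sqrt{\alpha(Z_t)}\,\Sigma(Z_t)\,dW_t,\qquad Z_0=z_0,
\end{equation}
has two solutions with $P^\pm\big(\pm\langle\ell,Z_T-z_0\rangle>0\big)>1-\e$.
\end{theorem}

Together with the classical results, this answers the opening question for all $B$, $p_0$ and $d$.

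\begin{corollary}\label{cor:class}
Let Assumption \ref{ass:B} hold. The martingale problem for \eqref{eq:A} is well posed for all $(a_{ij})$ satisfying Assumption \ref{ass:a} if and only if $p_0=d\le2$.
\end{corollary}

It also applies to the arithmetic Asian options that motivate \cite{LPP}. A measurable local volatility may say almost nothing about the price of a digital option on the average.

\begin{corollary}\label{cor:asian}
For all $S_0,T>0$ and $\e\in\,]0,1[$ there is a Borel function $\sigma$, bounded above and away from zero, such that the system $dS_t=\sigma(t,S_t,A_t)S_t\,dW_t$, $dA_t=S_t\,dt$, $A_0=0$, has two solutions with
$P^+(A_T/T>S_0)>1-\e$ and $P^-(A_T/T>S_0)<\e$.
\end{corollary}

Our second main result shows that neither the position nor the size of the singular set in Theorem \ref{th:non} can be improved. For $a\in\Bc_M$ set
\[
 E(a):=\Big\{x_0\in\R:\ \limsup_{(x,v)\to(x_0,0)}|a(x,v)-a(x,0)|>0\Big\}.
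\]
Every point of $E(a)\times\{0\}$ is a discontinuity point of $a$.

\begin{theorem}[\bf Uniqueness]\label{th:uni}
For every $M\ge1$ there is $\theta>0$ such that, if $a\in\Bc_M$ and $E(a)$ has zero $\theta$-dimensional Hausdorff measure, then \eqref{eq:L} has a unique solution from every starting point. In particular, uniqueness holds for all $M$ whenever $E(a)$ has Hausdorff dimension zero.
\end{theorem}

No regularity is required away from the axis, and none is required in $x$. For \eqref{eq:L}, the theorem covers the continuous coefficients of \cite{Men,Pri} and measurable coefficients independent of $v$, a structure considered in \cite{Zha}. Its non-degenerate counterpart is Safonov's theorem on small sets of discontinuities \cite{Saf94}, which followed an argument of Caffarelli for one point and the papers \cite{CEF,Kry92}. We borrow from these works the idea of using the Harnack inequality on spheres around a singular point. It is available here because the Langevin particle winds around the points of the axis. We do not determine the best exponent $\theta(M)$, nor the smallest $M$ for which uniqueness fails.

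Section \ref{sec:prel} contains the time change and two standard tools. Theorems \ref{th:non} and \ref{th:gen} and their corollaries are proved in Section \ref{sec:non}, and Theorem \ref{th:uni} in Section \ref{sec:uni}. The estimates that we quote are stated in Appendix \ref{app}. Those of \cite{HZ} enter only Theorem \ref{th:non}-c) and Theorem \ref{th:uni}; the counterexample itself does not use them.

\section{Preliminaries: time change and occupation estimate}\label{sec:prel}

A \emph{solution} of \eqref{eq:O} is a pair $(\xi,\beta)$ on a filtered probability space, where $\beta$ is an $(\F_s)$-Brownian motion and $\xi$ is adapted and satisfies \eqref{eq:O}. If $b\in\Bc_M$ is smooth, \eqref{eq:O} has exactly one solution for each continuous path $\beta$, and this solution is increasing in $x$. We set $\tau_R=\inf\{s\ge0:|\beta_s|\ge R\}$.

\begin{lemma}\label{lem:time}
Let $a\in\Bc_M$ and $b=1/a$. The relations
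\begin{equation}\label{eq:clock}
 (X,V)_{C_s}=(\xi,\beta)_s,\qquad C_s=\int_0^sb(\xi_u,\beta_u)\,du,
\end{equation}
define a bijection between the laws of solutions of \eqref{eq:L} and those of \eqref{eq:O} with the same starting point.
\end{lemma}
\begin{proof}
The inverse of $C$ is $t\mapsto\int_0^ta(X_u,V_u)\,du$, so \eqref{eq:clock} is a Borel bijection of the path space. This inverse is the quadratic variation of $V$, and the claim follows from L\'evy's characterization of Brownian motion.
\end{proof}

\begin{lemma}\label{lem:occ}
\begin{enumerate}
\item[a)] Let $R>0$ and let $H$ be a compact set disjoint from the axis. Every solution of \eqref{eq:O} with $b\in\Bc_M$ satisfies
\[
 E\int_0^{\tau_R}|g\one_H|(\xi_s,\beta_s)\,ds\le C(M,R,H)\,\|g\|_{L^2}
\]
for all Borel functions $g$.
\item[b)] Let $b_k,b\in\Bc_M$ and $b_k\to b$ in $L^2_{\rm loc}$. Any sequence of solutions with coefficients $b_k$ and a common starting point is tight, and its limit points are solutions with coefficient $b$. In particular, solutions exist for all $b\in\Bc_M$.
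\end{enumerate}
\end{lemma}
\begin{proof}
a) Choose $\rho<R/2$ with $H\subset\{|v|\ge2\rho\}$. Consider the successive time intervals before $\tau_R$ that begin when $|\beta|\ge2\rho$ and end when $|\beta|\in\{\rho,R\}$. Their expected number is at most $R/\rho$. On each of them $\xi$ is monotone, with speed in $[\rho/M,MR]$. If the distance covered by $\xi$ is used as time, $\beta$ becomes a martingale whose quadratic variation has density in $[1/(MR),M/\rho]$. Apply Theorem \ref{th:class}-a) on each interval.

b) Tightness follows from $|\dot\xi|\le M|\beta|$. In the limit, $\beta$ is a Brownian motion for the filtration of the pair. The estimate in a) also holds in the limit, first for continuous $g$ supported away from the axis and then for Borel $g$. Up to time $s\wedge\tau_R$ all paths stay in a fixed compact set $H'$. Hence, for continuous $\tilde b\in\Bc_M$ and any $\rho>0$,
\[
 E\int_0^{s\wedge\tau_R}|\beta|\,|b_k-\tilde b|(\xi^k,\beta)\,du\le M\rho s+C_\rho\|b_k-\tilde b\|_{L^2(H')},
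\]
and likewise for the limit process with $b$ in place of $b_k$. Take $\rho$ small and then $\tilde b$ close to $b$ to pass to the limit in \eqref{eq:O}.
\end{proof}

\section{Two diffusions with the same generator}\label{sec:non}

The construction depends on an integer $n$, a ratio $r\in\,]0,\frac1{10}]$, a small speed $\eta>0$ and a large speed $\Lambda$, chosen in this order. In this section $\delta:=n^{-3}$ and $\tau:=\tau_1$.

\begin{notation}\label{not:cell}
Set
\[
 Q=\,]-6,6[\,\times\,]-2r,2r[,\qquad \Phi_j(x,v)=(j+r^3x,rv),\quad j=-2,\dots,2,
\]
and $\ell_j=j-r^3$ for $|j|\le2$, $\ell_3=5$. Fix smooth functions $\gamma,\chi:\R\to[0,1]$ such that
\begin{itemize}
\item $\gamma$ has compact support in $]-3,6[$ and, for $|j|\le 2$, it vanishes on the \emph{wall} $[j-\frac{r^3}2,j+\frac{r^3}2]$ and equals $1$ on $[j+r^3,\ell_{j+1}]$;
\item $\chi$ is positive exactly on $]r,\frac{3r}2[$.
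\end{itemize}
Finally, let $g(x,v)=\gamma(x)\chi(v)+\gamma(-x)\chi(-v)$.
\end{notation}

\begin{definition}
A \emph{cell} is a function $h\in C_0^\infty(Q)$, extended by zero, with $0\le h\le\Lambda$. A cell is \emph{right-moving} if, for all $x\ge-1$ and $|v|\le2r$, the solution of \eqref{eq:O} with $b=\eta+h$ satisfies $P(\xi_\tau\ge4)\ge1-\delta$.
\end{definition}

For a cell $h$ we define
\begin{equation}\label{eq:R}
 \Rc h=\Lambda g+\sum_{j=-2}^2h\circ\Phi_j^{-1}.
\end{equation}
The first term is supported in $\{|v|\ge r\}$. The others are supported in the disjoint boxes $\Phi_j(Q)\subset\{|v|<2r^2\}$. Thus $\Rc h$ is a cell. Moreover,
\begin{equation}\label{eq:noreturn}
 \Rc h=0\quad\text{on }\{x\ge3,\ v\le0\}.
\end{equation}
The following is the key result.

\begin{proposition}\label{prop:key}
Suppose that $n$ is large, that $r$ is small depending on $n$, and that $\eta$ and $1/\Lambda$ are small depending on $n$, $r$ and $\chi$. Then a right-moving cell exists, and $\Rc h$ is right-moving whenever $h$ is.
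\end{proposition}

To pass to the limit we shall use maximal solutions.

\begin{lemma}\label{lem:max}
Let $b\in\Bc_M$ be smooth, with bounded derivatives, on $\{|v|\ge\rho\}$ for each $\rho>0$. There are $b_k\in\Bc_M\cap C_b^\infty$, equal to $b$ for $|v|\ge2/k$, with the following property. For every $x$ and every continuous path $\beta$, the corresponding solutions $\xi^k$ converge locally uniformly to a solution $\xi^+$ of the integral equation \eqref{eq:O} with coefficient $b$, and $\xi^+$ dominates every other solution.
\end{lemma}

\subsection{Proofs}

\subsubsection{Proof of Proposition \ref{prop:key}}

Fix $x\ge-1$ and $|v|\le2r$. Set $T_0=0$ and, for $i\ge1$,
\[
 S_i=\inf\{s\ge T_{i-1}:|\beta_s|\le2r^2\},\qquad T_i=\inf\{s\ge S_i:|\beta_s|=r\},\qquad U_i=\{\beta_{T_i}=r\}.
\]
During $[S_i,T_i]$ the term $g$ in \eqref{eq:R} is inactive. During $[T_{i-1},S_i[$ the copies of $h$ are inactive and $\beta$ has constant sign.

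\medskip\noindent\emph{Step 1: choice of the parameters.} Consider the following events, which depend only on $\beta$:
\begin{itemize}
\item[$G_1$:] at least six of $U_1,\dots,U_n$ occur;
\item[$G_2$:] $S_{n+1}<\tau$;
\item[$G_3$:] $\eta\tau<r^3/2$;
\item[$G_4$:] $\Lambda\int_{T_i}^{S_{i+1}}\beta_s\chi(\beta_s)\,ds\ge7$ for each $i\le n$ such that $U_i$ occurs.
\end{itemize}
Since $P(U_i\mid\F_{S_i})\ge\frac12-r\ge\frac13$, we have $P(G_1^c)\le\binom n5(2/3)^{n-5}$. We take $n\ge6$ so large that this is at most $\delta/5$. A Brownian motion started in $[-2r,2r]$ reaches $\pm1$ before $0$ with probability at most $2r$. Hence $P(G_2^c)\le2r(n+1)\le\delta/5$ for small $r$. Since $E\tau\le1$, we have $P(G_3^c)\le2\eta r^{-3}\le\delta/5$ for small $\eta$. Given $U_i$, the integral in $G_4$ is almost surely positive and its law depends only on $r$ and $\chi$. So $P(G_4^c)\le\delta/5$ for large $\Lambda$. None of these choices depends on $h$, $x$ or $v$.

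Let $G=G_1\cap\dots\cap G_4$. On $G$, the background speed $\eta$ accounts for a total displacement smaller than $r^3/2$ up to time $\tau$.

\medskip\noindent\emph{Step 2: a first cell.} Let $h_0=\Lambda\gamma_0(x)\chi(v)$, where $\gamma_0\in C_0^\infty(]-6,6[)$ takes values in $[0,1]$ and equals $1$ on $[-2,5]$. This cell vanishes for $v\le0$. On $G$, the solution therefore moves left by less than $r^3/2$ in total before $\tau$. By $G_1$, $G_2$ and $G_4$ it enters $[5,\infty[$ before $\tau$. Thus $\xi_\tau\ge4$ on $G$, and $h_0$ is right-moving.

\medskip\noindent\emph{Step 3: errors.} Let $h$ be right-moving. For each $i$, the process $\beta^i_s=r^{-1}\beta_{S_i+r^2s}$ is a Brownian motion started in $[-2r,2r]$, and it reaches $\pm1$ at time $r^{-2}(T_i-S_i)$. Let $y^i$ solve \eqref{eq:O} with coefficient $\eta+h$, driving path $\beta^i$ and initial value $-1$. Call \emph{error} the event
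\[
 F_i=\big\{y^i_{r^{-2}(T_i-S_i)}<4\big\}\in\F_{T_i}.
\]
By the strong Markov property $P(F_i\mid\F_{S_i})\le\delta$. The probability that two or more of $F_1,\dots,F_n$ occur is thus at most $\binom n2\delta^2\le\delta/5$. Let $\xi$ solve \eqref{eq:O} with coefficient $\eta+\Rc h$. It remains to show that $\xi_\tau\ge4$ on every path in $G$ with at most one error. We fix such a path.

\medskip\noindent\emph{Step 4: one error is corrected.} Outside the intervals $[S_i,T_i]$, the coefficient on the walls equals $\eta$. By $G_3$,
\begin{equation}\label{eq:wall}
 \text{$\xi$ cannot cross half of a wall during }[T_i,S_{i+1}],\qquad 0\le i\le n .
\end{equation}
Set $J_1=-1$ and, as long as $J_i<3$,
\[
 J_{i+1}=\begin{cases}J_i-1&\text{on }F_i,\\ J_i+1&\text{on }U_i\setminus F_i,\\ J_i&\text{otherwise.}\end{cases}
\]
Among the indices $i\le n$, at most one is of the first kind and at least five are of the second. Therefore $J_i\ge-2$ throughout, $J_i\ge-1$ if $F_i$ occurs, and $J$ reaches $3$ at some index $i\le n+1$. We prove by induction, up to that index, that
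\begin{equation}\label{eq:level}
 \xi_{S_i}\ge\ell_{J_i}.
\end{equation}
For $i=1$ this follows from $x\ge-1$ and \eqref{eq:wall}.

Assume \eqref{eq:level} with $j:=J_i\le2$. By scaling, $Y_s=j+r^3y^i_{r^{-2}(s-S_i)}$ solves the equation with coefficient $\eta+h\circ\Phi_j^{-1}$ on $[S_i,T_i]$, starting from $\ell_j$. By $G_3$ it stays within distance $7r^3$ of $j$. So it does not meet the other copies of $h$, and it solves the same equation as $\xi$. Hence $\xi\ge Y$ on $[S_i,T_i]$. There are three cases.
\begin{itemize}
\item On $F_i$ we have $\xi_{T_i}\ge j-7r^3$ and $j-1\ge-2$. By \eqref{eq:wall}, the wall at $j-1$ gives $\xi_{S_{i+1}}\ge\ell_{j-1}$.
\item Outside $F_i\cup U_i$ we have $\xi_{T_i}\ge j+4r^3$. The wall at $j$ gives $\xi_{S_{i+1}}\ge\ell_j$.
\item On $U_i\setminus F_i$ we again have $\xi_{T_i}\ge j+4r^3$, and $\xi$ increases on $[T_i,S_{i+1}]$. Its speed is at least $\Lambda\beta\chi(\beta)$ as long as $\xi\le\ell_{j+1}$. By $G_4$, $\xi_{S_{i+1}}\ge\ell_{j+1}$.
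\end{itemize}
This proves \eqref{eq:level}. Thus $\xi\ge\ell_3=5$ at some time before $\tau$. By \eqref{eq:noreturn} and $G_3$, we conclude that $\xi_\tau\ge4$.\qed

\subsubsection{Proof of Lemma \ref{lem:max}}

Let $\zeta$ be a smooth cut-off function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
\[
 L_k=\sup_{|v|\ge1/k}|\p_xb|,\qquad \e_k=k^{-1}e^{-kL_k},\qquad b_k=\zeta(kv)m_k(v)+(1-\zeta(kv))\,b,
\]
where $m_k$ is smooth and non-decreasing, equal to $1/M$ for $v\le-\e_k$ and to $M$ for $v\ge\e_k$. Then $|\p_xb_k|\le L_k$ and $vb\le vb_k+M\e_k$. If $\xi$ is any solution for $b$, Gronwall's lemma gives
\[
 (\xi_s-\xi^k_s)^+\le Ms\,\e_k\exp\Big(L_k\int_0^s|\beta_u|\,du\Big)\longrightarrow0 .
\]
The function $vb$ is continuous on $\R^2$ and $vb_k\to vb$ uniformly. So the sequence $(\xi^k)$, which is locally equi-Lipschitz, has only solutions as limit points. Each of them dominates all solutions, and hence they coincide.\qed

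\subsubsection{Proof of Theorem \ref{th:non}}

Choose the parameters as in Proposition \ref{prop:key}, with two further requirements. First, $4\delta<\e$ and $\log5/\log r^{-3}<\e$. Second, if $\tau'$ is the hitting time of $3$ by $\beta$ started from $0$, then
\begin{equation}\label{eq:eta}
 P\Big(\eta\int_0^{\tau'}|\beta_s|\,ds\ge1\Big)\le\delta .
\end{equation}
For a word $w=(j_1,\dots,j_k)$ in $\{-2,\dots,2\}$, possibly empty, let $\Phi_w=\Phi_{j_1}\circ\dots\circ\Phi_{j_k}$. Let $\omega\in C_b^\infty(\R^2)$ be even, with values in $[0,1]$, equal to $1$ on $\{x\ge1,\,v\ge2\}$ and vanishing outside $\{xv>0,\,|v|>1\}$. We define
\begin{equation}\label{eq:b}
 \frac1a=b=\eta+\Lambda\sum_wg\circ\Phi_w^{-1}+\Lambda'\omega .
\end{equation}
The constant $\Lambda'$ will be chosen below. The last term has no effect before time $\tau$, and serves only to obtain \eqref{eq:split} at a deterministic time.

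The terms of the series have disjoint supports, so $b\in\Bc_M$ for some $M$. Since $g$ is even and $\Phi_{-j}(-z)=-\Phi_j(z)$, the function $b$ is even. Let $K$ be the attractor of the five maps $x\mapsto j+r^3x$; it is a Cantor set of dimension $\log5/\log r^{-3}$. The series is locally finite outside $K\times\{0\}$, and it has finitely many non-zero terms on each set $\{|v|\ge\rho\}$. Lemma \ref{lem:max} gives a maximal solution $\xi^+(x,\beta)$, which is Borel and non-anticipative because the $\xi^k$ are. By symmetry, $\xi^-(x,\beta)=-\xi^+(-x,-\beta)$ is the minimal solution. Let $P_z^\pm$ be the laws associated with $(\xi^\pm,\beta)$ by Lemma \ref{lem:time}.

\medskip\noindent\underline{Part a):} by Proposition \ref{prop:key}, all the cells $\Rc^kh_0$ are right-moving. The coefficient $\eta+\Rc^kh_0$ equals $b$ for $2r^{k+1}\le|v|\le1$. As in Lemma \ref{lem:max}, all limit points of the corresponding solutions solve \eqref{eq:O} on $[0,\tau]$, and so they lie below $\xi^+$. Fatou's lemma and symmetry give, for $|v|\le2r$,
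\begin{equation}\label{eq:pm}
 P(\xi^+_\tau\ge4)\ge1-\delta\quad\text{if }x\ge-1,\qquad\quad P(\xi^-_\tau\le-4)\ge1-\delta\quad\text{if }x\le1 .
\end{equation}
Solutions can be concatenated, so maximality implies the flow property
\begin{equation}\label{eq:flow}
 \xi^\pm_{s+u}(x,\beta)=\xi^\pm_u\big(\xi^\pm_s(x,\beta),\beta_{s+\cdot}\big).
\end{equation}
From any starting point, $(\xi^+,\beta)$ visits $[-1,1]\times[-2r,2r]$ with positive probability. Indeed, suppose for instance that $\xi^+<-1$ when $\beta$ first hits $0$. With positive probability $\beta$ then stays in $[-2r,2r]$ until $\int\big(M^{-1}(\beta\vee0)+M(\beta\wedge0)\big)ds$ exceeds any given number, and this forces the visit. At the time of the visit $\xi^-\le\xi^+\le1$. By \eqref{eq:pm} and \eqref{eq:flow}, $\xi^+\neq\xi^-$ with positive probability. Since $\xi^-\le\xi^+$, their laws differ, and thus $P_z^+\ne P_z^-$.

Now let $z=0$. We have $b=\eta$ on $\{x\ge3,\,v\le0\}$. By \eqref{eq:eta} and \eqref{eq:pm}, with probability at least $1-2\delta$ we have $\xi^+\ge3$ on $[\tau,\tau']$. On this event the clock \eqref{eq:clock} satisfies
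\[
 C_\tau\le(\eta+\Lambda)\tau,\qquad C_{\tau'}\ge\Lambda'\int_\tau^{\tau'}\one_{\{\beta_s\ge2\}}\,ds,
\]
and the last integral is almost surely positive. Choose $T$ large, and then $\Lambda'$ large, so that $C_\tau\le T\le C_{\tau'}$ outside a further event of probability at most $2\delta$. Then $P_0^+(X_T\ge3)\ge1-4\delta$, and symmetrically for $P_0^-$. Replacing $a$ by $a(T^{3/2}x,T^{1/2}v)$ gives \eqref{eq:split}. This scaling does not affect the other assertions.

\medskip\noindent\underline{Part b):} take $a_k^\pm(z)=1/b_k(\pm z)$, with $b_k$ from Lemma \ref{lem:max}. We know that $\xi^k\to\xi^+$. Since $\beta_s\ne0$ for almost every $s$, the clocks \eqref{eq:clock} and their inverses converge as well, almost surely and locally uniformly. The same holds for $\xi^-$.

\medskip\noindent\underline{Part c):} by \eqref{eq:flow}, the processes $(\xi^\pm,\beta)$ are strong Markov. This property is preserved by the time change \eqref{eq:clock}, since $C$ is a continuous, strictly increasing additive functional.

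Let $p^\pm(t,z;\cdot)$ be the transition functions. For $\varphi\in C_b^\infty$ with $|\varphi|\le1$, the expectation of $\varphi(X_t,V_t)$ under the coefficient $a_k^\pm$ is a smooth solution of the backward equation. By Theorem \ref{th:HZ}-c) it is locally H\"older continuous in $(t,z)\in\,]0,\infty[\,\times\R^2$, uniformly in $k$ and $\varphi$. By Part b), the map $(t,z)\mapsto p^\pm(t,z;\cdot)$ is then continuous in total variation. This gives the strong Feller property.

The processes spend no time on the axis. So the axis is $p^\pm(t,z;\cdot)$-null for almost every $t$, and by continuity for every $t>0$. On $]0,\infty[\,\times D$, the measure $p^\pm(t,z;dz')\,dt$ solves the forward equation in the sense of distributions. It has a smooth density there by H\"ormander's theorem \cite{Hor}. By continuity again, this is a density of $p^\pm(t,z;\cdot)$ for every $t>0$.\qed

\subsubsection{Proofs of Theorem \ref{th:gen} and of the corollaries}

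\begin{proof}[Proof of Theorem \ref{th:gen}]
We may assume $\e<1/2$. Let $a$ and $a_k^\pm$ be given by Theorem \ref{th:non} for $\e/2$, and choose $\kappa>0$ with $P_0^\pm(\pm X_1>\kappa)>1-\e/2$. For $\lambda\in\,]0,1]$ set
\[
 \Pi(z)=\big(\lambda^{-3}\langle\ell,z-z_0\rangle,\ \lambda^{-1}\psi(z)\big),\qquad q=|\Sigma^\top\nabla\psi|^2 .
\]
By \eqref{eq:turn} there is a ball $O$ centred at $z_0$ on which $\Sigma^\top\ell=0$ and $q$ is bounded away from zero. In particular $\Pi$ is a submersion on $O$. Let $\zeta\in C_0^\infty(O)$ be a cut-off function equal to $1$ on a smaller concentric ball $O'$, and define
\[
 \alpha=1-\zeta+\zeta\,\frac{a\circ\Pi}q,\qquad \alpha_k^\pm=1-\zeta+\zeta\,\frac{a_k^\pm\circ\Pi}q .
\]
These functions are bounded above and away from zero, uniformly in $\lambda$ and $k$. The function $\alpha$ is smooth outside $\Pi^{-1}(K\times\{0\})\cap\operatorname{supp}\zeta$, a compact set of dimension at most $d-2+\dim K$.

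Let $Z^{k,\pm}$ solve \eqref{eq:G} with coefficient $\alpha_k^\pm$. By It\^o's formula, until the exit from $O'$ the process $t\mapsto\Pi(Z^{k,\pm}_{\lambda^2t})$ solves \eqref{eq:L} with coefficient $a_k^\pm$, up to an additional drift in the second equation which is bounded by $C\lambda$. The exit occurs before $t=1$ with probability at most $C\lambda$. Here $C$ is independent of $k$ and $\lambda$. Girsanov's theorem, uniqueness for $a_k^\pm$ and Theorem \ref{th:non}-b) give
\begin{equation}\label{eq:gir}
 \liminf_{k\to\infty}P\big(\pm\langle\ell,Z^{k,\pm}_{\lambda^2}-z_0\rangle\ge\kappa\lambda^3\big)>1-\e/2-C\lambda .
\end{equation}
Fix $\lambda$ with $C\lambda<\e/2$, and let $T=\lambda^2$.

The laws of $Z^{k,\pm}$ are tight, by the growth assumption. Let $P^\pm$ be limit points. The events in \eqref{eq:gir} are closed, so $P^\pm$ satisfy the stated bound. It remains to check that they solve \eqref{eq:G}. Let $N_\rho=\operatorname{supp}\zeta\cap\{|\psi|\le\rho\}$. Extend $\psi|_O$ to a smooth compactly supported function. Since $q$ is bounded below on $O$, the occupation time formula shows that the expected time spent in $O\cap\{|\psi|<2\rho\}$ before time $t$ is at most $C_t\rho$, uniformly in $k$. This set is open and contains $N_\rho$, so the bound also holds in the limit. Outside $N_\rho$, the function $\alpha$ is continuous and equals $\alpha_k^\pm$ for large $k$. We can therefore pass to the limit in the martingale problem.
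\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
If $p_0=d$, the linear drift is removed by Girsanov's theorem. The problem is then well posed for $d\le2$ by \cite{Kry69} and \cite[Exercises 7.3.3 and 7.3.4]{SV}, and it can be ill posed for $d\ge3$ by \cite{Nad}. Let $p_0<d$ and $\Sigma=(I_{p_0},0)^\top$. By Assumption \ref{ass:B}, the range of $\Sigma$ is not $B$-invariant. So there is $\ell$ with $\Sigma^\top\ell=0$ and $\Sigma^\top B^\top\ell\ne0$. Apply Theorem \ref{th:gen} with $\mu(z)=Bz$ and $z_0=0$, and take $(a_{ij})=\alpha I_{p_0}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:asian}]
Apply Theorem \ref{th:gen} to $z=(t,S,A)$, with $\mu=(1,0,S)$, $\Sigma=(0,S,0)^\top$, $z_0=(0,S_0,0)$ and $\langle\ell,z\rangle=A-S_0t$. Then $\psi=S-S_0$ and \eqref{eq:turn} holds. This proves the claim for one maturity. The others are obtained by passing to $(S_{ct},A_{ct}/c)$ with $c>0$.
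\end{proof}

\section{Uniqueness}\label{sec:uni}

Fix a starting point $z_0=(x_0,v_0)$ and $R>2+|v_0|$. In this section $\tau:=\tau_R$. For smooth $b\in\Bc_M$ we set
\[
 u_b(x,v)=E_{x,v}[\tanh\xi_\tau],\qquad |v|\le R .
\]
This function is continuous, bounded by $1$ and non-decreasing in $x$. By the Markov property and H\"ormander's theorem, it is a smooth solution of
\begin{equation}\label{eq:pde}
 \tfrac12\p_{vv}u+v\,b\,\p_xu=0
\end{equation}
in the open strip $\{|v|<R\}$. Smooth solutions of \eqref{eq:pde} obey the maximum principle, by It\^o's formula.

\begin{notation}
For $c\in\R$ and $\rho>0$, we denote by $D_\rho(c)$ the open ellipse $\{\rho^{-6}(x-c)^2+\rho^{-2}v^2<1\}$, and we write $D_\rho=D_\rho(0)$.
\end{notation}

Theorem \ref{th:uni} rests on three statements. The first bounds the influence of one small neighbourhood of a point of the axis. The second compares an arbitrary solution with smooth problems. The third is a perturbative uniqueness result.

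\begin{proposition}\label{prop:one}
There are $\theta=\theta(M)\in\,]0,1[$ and $C=C(M,R)$ such that, if $b,b'\in\Bc_M$ are smooth and agree outside $D_r(c)$, then $\sup|u_b-u_{b'}|\le Cr^{3\theta}$.
\end{proposition}

\begin{proposition}\label{prop:app}
Let $b\in\Bc_M$ and let $(\xi,\beta)$ solve \eqref{eq:O} from $z_0$. There are smooth $b_k^\pm\in\Bc_M$, converging to $b$ in $L^2_{\rm loc}$, such that
\[
 \limsup_{k\to\infty}u_{b_k^-}(z_0)\le E[\tanh\xi_\tau]\le\liminf_{k\to\infty}u_{b_k^+}(z_0).
\]
\end{proposition}

\begin{lemma}\label{lem:small}
There is an absolute constant $\e_0>0$ such that uniqueness holds for \eqref{eq:O} whenever $b\in\Bc_M$ and every point of the axis has a neighbourhood on which $|b-1|\le\e_0$.
\end{lemma}

\subsection{Proofs}

\subsubsection{Proof of Proposition \ref{prop:one}}

We may assume $r\le1/8$. We take $c=0$ to lighten the notation. Write $u=u_b$, $u'=u_{b'}$ and $m=\sup(u-u')$. By symmetry it is enough to bound $m$, and we may assume $m>0$.

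The difference $u-u'$ is bounded, solves \eqref{eq:pde} outside $D_r$ and vanishes for $|v|=R$. By optional stopping, it attains the value $m$ in $\overline D_r$. Thus $f=m-(u-u')$ is non-negative, solves \eqref{eq:pde} outside $D_r$ and vanishes at a point of $\overline D_r$. Stopping when $\beta$ leaves $]r,R[$, we also get
\begin{equation}\label{eq:flow2}
 f(0,v)\ge m\,\frac{v-r}R,\qquad r<v<R .
\end{equation}
Let $w$ be that one of the functions $u-u(0)$ and $u'-u'(0)$ which has the larger supremum norm on $\overline D_{2r}$, and call this norm $\nu$. Then $f\le4\nu$ on $\overline D_{2r}$, and so $\nu>0$ by \eqref{eq:flow2}.

Let $H\ge2$ be the constant of Lemma \ref{lem:ell}, and set
\[
 \kappa=H^{-2},\qquad h=f+\frac{4\nu}\kappa,\qquad \rho_k=2^kr,\qquad A_k=\max_{\p D_{\rho_k}}\frac{|w|}h\quad(0\le k\le N),
\]
where $N\ge3$ is defined by $\rho_N\le1<\rho_{N+1}$. We claim that
\begin{equation}\label{eq:three}
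 A_k\le(1-\kappa)\max\{A_{k-1},A_{k+1}\},\qquad 1\le k\le N-1 .
\end{equation}
Let $A$ be the maximum on the right. By the maximum principle, $Ah\pm w$ are non-negative solutions between $\p D_{\rho_{k-1}}$ and $\p D_{\rho_{k+1}}$. Now $w$ solves an equation of the form \eqref{eq:pde} in the whole of $D_{\rho_k}$, and $w(0)=0$. Hence $w$ vanishes at some point $z^*$ of the connected set $\p D_{\rho_k}$. For $z\in\p D_{\rho_k}$, two applications of Lemma \ref{lem:ell} give
\[
 (Ah\pm w)(z)\ge H^{-1}Ah(z^*)\ge\kappa Ah(z),
\]
which is \eqref{eq:three}.

We have $A_0\le\kappa/4$. Since $|w|$ attains the value $\nu$ on $\p D_{2r}$,
\[
 A_1\ge\frac{\kappa}{4(1+\kappa)}>(1-\kappa)A_0 .
\]
By \eqref{eq:three} and induction, $A_{k+1}\ge A_k/(1-\kappa)$ for $1\le k\le N-1$. As $|w|\le2$, it follows that $h\le C(1-\kappa)^N$ at some point of $\p D_{\rho_{N-1}}$. By Lemma \ref{lem:ell} the same holds at $(0,\rho_{N-1})$. Finally $\rho_{N-1}-r\ge1/8$, so \eqref{eq:flow2} yields $m\le CR(1-\kappa)^N$. This is the claim, with $2^{-3\theta}=1-\kappa$.\qed

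\subsubsection{Proof of Proposition \ref{prop:app}}

We construct $b_k^+$. For $b_k^-$ it suffices to exchange $M$ and $1/M$ below.

Fix $\rho\in\,]0,1[$. Let $b^\rho$ be equal to $M$ for $0<v<\rho$, to $1/M$ for $-\rho<v\le0$, and to $b$ elsewhere, so that $vb\le vb^\rho$. For $k>4/\rho$ let $b_k$ be the mollification of $b^\rho$ at scale $1/k$, and set $u_k=u_{b_k}$ and $p_k=\p_xu_k\ge0$. By a diagonal argument as $\rho\to0$, it is enough to prove that
\begin{equation}\label{eq:goal}
 E[\tanh\xi_\tau]\le\liminf_{k\to\infty}u_k(z_0).
\end{equation}
Let $O\Subset\{|v|<R\}$ be an open rectangle containing $z_0$, and let $\sigma$ be the exit time of $(\xi,\beta)$ from $O$. By It\^o's formula,
\begin{equation}\label{eq:ito}
 E[u_k(\xi_\sigma,\beta_\sigma)]-u_k(z_0)=E\int_0^\sigma\beta\,(b-b_k)\,p_k\,ds\le E\int_0^\sigma|\beta|\,|b^\rho-b_k|\,p_k\,ds ,
\end{equation}
where the functions are evaluated at $(\xi_s,\beta_s)$. We show that the right-hand side tends to zero.

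\medskip\noindent\emph{Step 1: near the axis.} For $|v|<\rho/2$ the coefficient $b_k$ does not depend on $x$, so $p_k$ solves the same equation as $u_k$ there. Each point $z$ with $|v|\le\rho/4$ lies on some $\p D_{\rho/4}(c)$. Lemma \ref{lem:ell}, the minimum principle and the mean value theorem give
\[
 p_k(z)\le H\min_{\overline{D}_{\rho/4}(c)}p_k\le H(4/\rho)^3 .
\]
In this region $b_k=b^\rho$ unless $|v|\le1/k$. Its contribution to \eqref{eq:ito} is therefore $O(1/k)$.

\medskip\noindent\emph{Step 2: away from the axis.} Let $\zeta$ be smooth with compact support in $\{0<v<R\}$ or in $\{-R<v<0\}$. On this support $vb_k$ has constant sign and is bounded away from zero. For $u=u_k$, integration by parts in \eqref{eq:pde} gives
\begin{align*}
 2\int\zeta^4vb_k(\p_xu)^2&=4\int\zeta^3\p_v\zeta\,\p_vu\,\p_xu-2\int\zeta^3\p_x\zeta\,(\p_vu)^2,\\
 \int\zeta^2(\p_vu)^2&=2\int\zeta^2vb_k\,u\,\p_xu-2\int\zeta\,\p_v\zeta\,u\,\p_vu .
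\end{align*}
The first identity implies $\|\zeta^2\p_xu\|_{L^2}\le C\|\zeta\p_vu\|_{L^2}$. Since $|u|\le1$, the second then implies $\|\zeta\p_vu\|_{L^2}\le C$. Thus $(p_k)$ is bounded in $L^2(O')$, where $O'=O\cap\{|v|\ge\rho/4\}$. By Lemma \ref{lem:occ}-a), the occupation measure of $(\xi,\beta)$ up to $\sigma$ has a density $G\in L^2(O')$ on $O'$. The contribution of $O'$ to \eqref{eq:ito} is at most $C\|G(b^\rho-b_k)\|_{L^2(O')}$, which tends to zero by dominated convergence.

\medskip\noindent\emph{Step 3: conclusion.} Before $\tau$ every solution has speed at most $MR$. Hence $|u_k(x,v)-\tanh x|\le MR(R^2-v^2)$, and
\[
 \big|E[u_k(\xi_\sigma,\beta_\sigma)]-E[\tanh\xi_\tau]\big|\le2MR\,E[\tau-\sigma].
\]
Letting $O$ increase to the whole strip, we obtain \eqref{eq:goal}.\qed

\subsubsection{Proof of Lemma \ref{lem:small}}

By the localization principle for martingale problems (\cite[Theorems 6.6.1 and 10.1.1]{SV}; see also \cite{Pri}), it is enough to show that near each point the function $vb$ agrees with the coefficient of a well-posed equation $\dot\xi=f(\xi,\beta)$.

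Near a point off the axis, we can take $f$ of constant sign, with $|f|$ bounded above and away from zero. Using $\pm\xi$ as time, as in Lemma \ref{lem:time}, we obtain the one-dimensional equation of Theorem \ref{th:class}-b), which is well posed.

Near a point of the axis, we may assume that $|b-1|\le\e_0\le1/2$ everywhere. Then $a=1/b\in\Bc_2$ and $|a-1|\le2\e_0$. We apply the perturbation argument of \cite{SV} to \eqref{eq:L}. Let $p$ be the exponent of Theorem \ref{th:HZ}-a) for $M=2$. Two solutions from $z$ define bounded functionals $S_ig=E_i\int_0^Tg(t,X_t,V_t)\,dt$ on $L^p$, $i=1,2$. For $g$ and $w$ as in Theorem \ref{th:Lp}, It\^o's formula gives
\[
 S_ig=w(0,z)+S_i\big(\tfrac12(a-1)\p_{vv}w\big).
\]
Hence $\|S_1-S_2\|\le\e_0C_p\|S_1-S_2\|$, and $S_1=S_2$ if $\e_0C_p<1$. So the one-dimensional marginals are unique for every starting point. This implies uniqueness in law \cite[Theorem 6.2.3]{SV}. Existence is Lemma \ref{lem:occ}-b).\qed

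\subsubsection{Proof of Theorem \ref{th:uni}}

By Lemmas \ref{lem:time} and \ref{lem:occ}, we only have to prove uniqueness for \eqref{eq:O}. The map $\Psi(x)=\int_0^xdy/b(y,0)$ is bi-Lipschitz. If $\xi$ solves \eqref{eq:O}, then $\Psi(\xi)$ solves the same equation with the coefficient $\hat b\in\Bc_{M^2}$ defined by
\[
 \hat b(\Psi(x),v)=b(x,v)/b(x,0).
\]
After replacing $M$ by $M^2$, we may thus assume that $b=1$ on the axis, and that $b$ is continuous at $(x,0)$ for all $x$ outside a set of zero $\theta$-dimensional Hausdorff measure. Here $\theta$ is the exponent of Proposition \ref{prop:one}.

\medskip\noindent\emph{Step 1: the value $E[\tanh\xi_\tau]$ is the same for all solutions.} Let $E_0$ be the set of $x$ such that $(x,0)$ has no neighbourhood on which $|b-1|\le\e_0$. It is closed and has zero $\theta$-dimensional measure. Given $\e>0$, we can therefore cover $E_0\times\{0\}$ by a locally finite family of ellipses $D_{r_i/2}(c_i)$ with $\sum_ir_i^{3\theta}<\e$. Take cut-off functions $\zeta_i\in C_0^\infty(D_{r_i}(c_i))$ equal to $1$ on $D_{r_i/2}(c_i)$, and define
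\[
 \Tc b'=1+(b'-1)\prod_i(1-\zeta_i),\qquad b'\in\Bc_M .
\]
The map $\Tc$ preserves $\Bc_M$, smoothness and convergence in $L^2_{\rm loc}$. By Lemma \ref{lem:small}, the solution from $z_0$ with coefficient $\Tc b$ is unique in law. Let $U$ be the corresponding value of $E[\tanh\xi_\tau]$.

Let now $\xi$ be any solution for $b$, and let $b_k^\pm$ be given by Proposition \ref{prop:app}. Insert the factors $1-\zeta_i$ one at a time; on each compact set only finitely many of them matter. Proposition \ref{prop:one} gives
\[
 |u_{b_k^\pm}(z_0)-u_{\Tc b_k^\pm}(z_0)|\le C\e .
\]
By Lemma \ref{lem:occ}-b), and since $\tau$ is an almost surely continuous functional of $\beta$, we have $u_{\Tc b_k^\pm}(z_0)\to U$. Therefore $|E[\tanh\xi_\tau]-U|\le C\e$. As $U$ does not depend on $\xi$ and $\e$ is arbitrary, the step is complete.

\medskip\noindent\emph{Step 2: pathwise uniqueness for \eqref{eq:O}.} Let $\xi$ and $\xi'$ be solutions from $z_0$ on the same filtered space, with the same $\beta$. Then $\xi\vee\xi'$ and $\xi\wedge\xi'$ are also solutions. Applied to these, Step 1 shows that $\xi_\tau=\xi'_\tau$ almost surely.

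Suppose that the event $\{s<\tau,\ |\xi_s-\xi'_s|>\e\}$ had positive probability for some $s$ and $\e$. On this event, $\tau<s+\e/(2MR)$ with positive conditional probability, and then $\xi_\tau\neq\xi'_\tau$. This is impossible, so $\xi=\xi'$ on $[0,\tau]$. Since $R$ is arbitrarily large, pathwise uniqueness holds. Uniqueness in law follows from the Yamada--Watanabe theorem.\qed

\appendix
\section{Auxiliary PDE and occupation estimates}\label{app}

The first statement is classical; see \cite[Chapter 2]{Kry80} for a) and \cite[Exercises 7.3.2 and 7.3.3]{SV} for b).

\begin{theorem}\label{th:class}
\begin{enumerate}
\item[a)] Let $V$ be a continuous real martingale with $M^{-1}\le d\langle V\rangle_t/dt\le M$. Then $E\int_0^T|g|(t,V_t)\,dt\le C(M,T)\|g\|_{L^2}$.
\item[b)] If $a:\R^2\to[M^{-1},M]$ is Borel, then the equation $dV_t=\sqrt{a(t,V_t)}\,dW_t$ has a solution, unique in law, for every initial time and position.
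\end{enumerate}
\end{theorem}

The next one is the Calder\'on--Zygmund estimate for the Kolmogorov operator; see \cite{BCM,BCLP}.

\begin{theorem}\label{th:Lp}
Let $1<p<\infty$ and $g\in C_0^\infty(]0,T[\times\R^2)$. The bounded solution of $\p_tw+v\p_xw+\frac12\p_{vv}w=-g$, $w(T,\cdot)=0$, satisfies $\|\p_{vv}w\|_{L^p}\le C_p\|g\|_{L^p}$.
\end{theorem}

The following are special cases of the results of Hao and Zhang \cite[Theorem 1.1 and Section 2]{HZ}; see also \cite{LMMNSZ}. Parts b) and c) concern smooth solutions of
\begin{equation}\label{eq:kin}
 \p_tw+v\,\p_xw+\tfrac12a\,\p_{vv}w=0,\qquad M^{-1}\le a(t,x,v)\le M .
\end{equation}

\begin{theorem}\label{th:HZ}
\begin{enumerate}
\item[a)] There is $p=p(M)\in\,]1,\infty[$ such that every solution of \eqref{eq:L} with $a\in\Bc_M$ satisfies $E\int_0^T|g|(t,X_t,V_t)\,dt\le C(M,T)\|g\|_{L^p}$.
\item[b)] Let $Q_-=[-10,-9]\times[-1,1]^2$ and $Q_+=[-\frac34,-\frac14]\times[-\frac12,\frac12]^2$. There are a bounded open set $\Omega\supset Q_-\cup Q_+$ and a constant $C$, depending only on $M$, such that $\sup_{Q_+}w\le C\inf_{Q_-}w$ for every non-negative solution on $\Omega$.
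\item[c)] Solutions on a given open set with $|w|\le1$ are H\"older continuous on each compact subset, with exponent and constant depending only on $M$ and on the two sets.
\end{enumerate}
\end{theorem}

We conclude with the form of the Harnack inequality used in Section \ref{sec:uni}.

\begin{lemma}\label{lem:ell}
There is $H=H(M)\ge2$ such that every smooth non-negative solution of \eqref{eq:pde} on $D_{2\rho}(c)\setminus\overline D_{\rho/2}(c)$, with $b\in\Bc_M$, satisfies $\max_{\p D_\rho(c)}u\le H\min_{\p D_\rho(c)}u$.
\end{lemma}
\begin{proof}
By translation and scaling we may take $c=0$ and $\rho=1$, so that $\p D_1$ is the circle $z(t)=(\sin t,\cos t)$. If $\lambda=\lambda(M)>0$ is small, then for every $t_0$ the function
\[
 w(t,x,v)=u\big(\sin t_0+\lambda^2t\cos t_0+\lambda^3x,\ \cos t_0+\lambda v\big)
\]
is a non-negative solution on $\Omega$ of an equation of the form \eqref{eq:kin}. For $-10\le t\le0$, the point $z(t_0+\lambda^2t)$ has coordinates $(t,O(\lambda),O(\lambda))$. Theorem \ref{th:HZ}-b) thus gives
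\[
 u(z(s+s'))\le C\,u(z(s)),\qquad s\in\R,\quad \tfrac{17}2\lambda^2\le s'\le\tfrac{19}2\lambda^2 .
\]
Every number in $[2\pi,4\pi]$ is a sum of at most $2\lambda^{-2}$ such increments $s'$, and the lemma follows.
\end{proof}

\end{document}
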